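\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\RCD}{\mathrm{RCD}}

\title{\bf Convexity of the Regular Set under a\\ Lower Ricci Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By running two heat flows on different clocks, we prove a Bishop--Gromov inequality on $\RCD$ spaces in which the center of the ball moves along a minimal geodesic. Its error term has optimal order. It follows that the volume density is constant in the interior of every minimal geodesic, and that the regular set of a non-collapsed Ricci limit or $\RCD$ space is convex. We also construct collapsed Ricci limit spaces whose regular set is not convex.
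\end{abstract}

\section{Introduction}

Let $(X,\rho,\mu)$ be an $\RCD(-K,n)$ space, where $K\ge0$, $n\in(1,\infty)$ and $\mu$ has full support; see \cite{AGS,EKS}. Examples are complete $n$-dimensional Riemannian manifolds with $\Ric\ge-K$ and their measured Gromov--Hausdorff limits, called Ricci limit spaces. With $\kappa=\sqrt{K/(n-1)}$ and $\omega_n=\pi^{n/2}/\Gamma(\frac n2+1)$, set
$$V(r)=n\omega_n\int_0^r\Big(\frac{\sinh \kappa u}{\kappa}\Big)^{n-1}\dd u,\qquad v(x,r)=\frac{\mu(B(x,r))}{V(r)},$$
where $B(x,r)$ is the open ball and $V(r)=\omega_nr^n$ if $K=0$. The Bishop--Gromov inequality \cite{St} reads
\begin{equation}\label{BG} v(x,R)\le v(x,r),\qquad x\in X,\ 0<r<R.\end{equation}
Hence the volume density
$$\theta(x)=\lim_{r\to0}v(x,r)\in(0,\infty]$$
exists at every point. A point is \emph{regular} if all its tangent cones are isometric to one Euclidean space, and $\mathscr R$ denotes the set of regular points. The space is \emph{non-collapsed} if $\mu$ is the Hausdorff measure $\mathscr H^n$. This includes the limits of $n$-dimensional manifolds with $\Ric\ge -K$ whose unit balls at the base points have volume bounded away from zero. By \cite{CC1,DG}, in a non-collapsed space
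\begin{equation}\label{reg} \theta\le1,\qquad \mathscr R=\{\theta=1\}.\end{equation}
We call a set \emph{convex} if it contains every minimal geodesic between any two of its points.

Under a lower bound on sectional curvature, Petrunin \cite{P} proved that the tangent cones at interior points of a minimal geodesic are isometric, so that $\mathscr R$ is convex. For Ricci limit spaces, Colding and Naber \cite{CN} showed that these cones need not be isometric, but vary H\"older continuously when taken along the same sequence of scales. They deduced that almost every pair of points is joined by a minimal geodesic in $\mathscr R$. Deng \cite{D} extended this theory to $\RCD$ spaces.

H\"older continuity makes the regular points a closed subset of the interior of a geodesic. For non-collapsed limits with a two-sided Ricci bound, $\mathscr R$ is also open, and its convexity follows \cite{CN}. With only a lower bound the singular points may be dense, and to our knowledge the convexity of $\mathscr R$ has remained open, with or without collapsing. In this paper we settle both cases.

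Our main result is a version of (\ref{BG}) with two different centers.

\begin{thm}\label{T} There is a constant $C=C(K,n)$ with the following property. Let $\gamma:[0,\ell]\to X$ be a unit speed minimal geodesic with $\ell\le1$, and let $\delta\in(0,\frac12)$. Then for all $x,y\in\gamma([\delta\ell,(1-\delta)\ell])$,
\begin{equation}\label{MBG} v(y,R)\le v(x,r)\exp\Big[\frac{C}{\delta\log(R/r)}\Big],\qquad 0<r<R\le1.\end{equation}
\end{thm}

No non-collapsing assumption is made, and $R$ may be arbitrarily small compared with $\rho(x,y)$. For $r=R/2$ we recover the comparability of small balls along a geodesic from \cite{CN,D}. The new feature, already for smooth manifolds, is that the factor tends to $1$ as $R/r\to\infty$ while $x$ and $y$ stay apart. For instance, $v(y,R)\ge1-\varepsilon$ implies $v(x,r)\ge1-2\varepsilon$ for all $r\le R\e^{-C/(\delta\varepsilon)}$.

The order $1/\log(R/r)$ cannot be improved in general. For $\varepsilon\in(0,1)$, equip the flat half-plane $\R\times[0,\infty)$ with the measure $\e^{\varepsilon s}u^{1-\varepsilon^2}\dd s\,\dd u$. It is the product of an $\RCD(-1,1+\varepsilon^2)$ space and an $\RCD(0,2-\varepsilon^2)$ space, hence is $\RCD(-1,3)$. Take $\gamma(s)=(s,0)$ on $[0,1]$, $x=\gamma(\frac13)$ and $y=\gamma(\frac23)$. As $R\to0$ with $\Lambda=\log(R/r)\ge1$ fixed,
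$$\log\frac{v(y,R)}{v(x,r)}\to\frac\varepsilon3-\varepsilon^2\Lambda,$$
and this equals $1/(36\Lambda)$ when $\varepsilon=1/(6\Lambda)$.

\medskip

We turn to consequences of Theorem \ref{T}, beginning with the density.

\begin{cor}\label{C1} Along any minimal geodesic $\gamma:[0,\ell]\to X$, the function $\theta\circ\gamma$ is constant on $(0,\ell)$, and the constant is at least $\max\{\theta(\gamma(0)),\theta(\gamma(\ell))\}$. In particular, the sets $\{\theta\ge c\}$ and $\{\theta>c\}$ are convex for every $c$.
\end{cor}

It is known from \cite{H,BGHZ} that if $\theta$ is finite almost everywhere, then it is constant almost everywhere. Corollary \ref{C1} also covers geodesics lying in the exceptional null set. Together with (\ref{reg}), it answers the convexity question in the non-collapsed case.

\begin{cor}\label{C2} Let $X$ be non-collapsed.
\begin{enumerate}
\item[$(1)$] If a minimal geodesic contains a regular point, possibly as an endpoint, then all its interior points are regular. In particular, $\mathscr R$ is convex.
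\item[$(2)$] If $X$ is a non-collapsed Ricci limit of three-dimensional manifolds without boundary, then all tangent cones at all interior points of a given minimal geodesic are isometric.
\end{enumerate}
\end{cor}

The proof of Theorem \ref{T} starts from an idea of Wang \cite[Theorem 1.1(6)]{W}: one may compare the heat semigroup at two points using two different clocks, at a price determined by the dimension. Transportation versions of this principle were developed in \cite{BGL,EKS,K}, and we use the inequality of \cite{EKS}, which allows each clock to be advanced separately.

When two heat flows run simultaneously, a gap between their entropies improves the Wasserstein contraction by a term quadratic in the gap \cite{BGGK}. We instead run them one after the other. The improvement is then \emph{linear} in the gap, up to a change of scale. A minimal geodesic leaves room for only a bounded total improvement, so subdividing it forces the gap to be small.

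This subdivision resembles Petrunin's second variation argument \cite{P}, with heat kernels in place of nearby points. The short time Wasserstein distance between heat kernels was used to detect cone points by Erbar and Sturm \cite{ES}. The link between heat kernel entropy and volume ratios goes back to Ni \cite{N}.

\medskip

Our last result shows that non-collapsing cannot be dropped from Corollary \ref{C2}(1).

\begin{prp}\label{PP} Let $F\subset\R$ be any closed set. There exist a pointed Gromov--Hausdorff limit $X$ of complete six-dimensional manifolds with a uniform lower Ricci bound, and an isometric embedding $\gamma:\R\to X$, such that:
\begin{enumerate}
\item[$(1)$] $X$ is bi-Lipschitz to $\R^4$;
\item[$(2)$] $\gamma$ gives the only minimal geodesic between any two of its points;
\item[$(3)$] the singular set $X\setminus\mathscr R$ equals $\gamma(\R\setminus F)$.
\end{enumerate}
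\end{prp}

For $F=\R\setminus(0,1)$, the points $\gamma(0)$ and $\gamma(1)$ are regular, while every interior point of the unique minimal geodesic between them is singular. The construction realizes a weighted manifold by collapsing a warped sphere factor. This device is well known, see \cite{CC1,L,HNW}.

\section{Proofs}

Throughout, $C$ denotes constants depending only on $K$ and $n$. Let $\mathscr P_2$ be the space of probability measures on $X$ with finite second moment, and let $W_2$ be the $L^2$-Wasserstein distance. Write $\Ent(\nu)=\int f\log f\,\dd\mu$ for $\nu=f\mu$, and let $\delta_xP_t$ be the heat flow starting at $x$. Put
$$S(w)=\frac{4n}{K}\sinh^2\Big(\frac w2\sqrt{K/n}\Big),\qquad w\ge0,$$
with $S(w)=w^2$ if $K=0$. The function $S$ is convex and increasing, $S(w)\ge w^2$, and $S(w)=w^2+O(w^4)$ at $0$. Also $2w\le S'(w)\le Cw$ on $[0,1]$.

Apart from (\ref{BG}), the proof of Theorem \ref{T} uses only the following facts, see \cite[Definition 2.14 and Theorem 3.17]{EKS} and \cite{AGS}. The curve $t\mapsto\delta_xP_t$ in $(\mathscr P_2,W_2)$ is continuous on $[0,\infty)$, is locally absolutely continuous on $(0,\infty)$, and has finite entropy for $t>0$. For every $\nu\in\mathscr P_2$ of finite entropy and almost every $t>0$,
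\begin{equation}\label{EVI}\begin{split}
\frac{\dd}{\dd t}S(W_2(\delta_xP_t,\nu))\le{}& K\,S(W_2(\delta_xP_t,\nu))\\
&+2n\Big(1-\exp\Big[\frac{\Ent(\delta_xP_t)-\Ent(\nu)}n\Big]\Big).\end{split}\end{equation}
Moreover,
\begin{equation}\label{CT} W_2(\delta_xP_t,\delta_yP_t)\le\e^{Kt}\rho(x,y).\end{equation}

\begin{proof}[Proof of Theorem \ref{T}] For $x\in X$ and a scale $\tau\in(0,1]$, define
\begin{align*}
\nu_{x,\tau}&=\delta_xP_{\tau^2},& H_\tau(\nu)&=-\Ent(\nu)-\frac n2\log(4\pi\e\tau^2),\\
E_x(\tau)&=H_\tau(\nu_{x,\tau}),& G_x(\tau)&=\log\int_X\frac{\e^{-\rho(x,\cdot)^2/4\tau^2}}{(4\pi\tau^2)^{n/2}}\,\dd\mu.
\end{align*}
Let $\mathscr L$ be the class of Borel functions $\varphi:(0,1]\to[-\infty,\infty)$ bounded above by a multiple of $1+|\log\tau|$. Clearly $G_x\in\mathscr L$. The operator
$$A\varphi(\tau)=\frac1\tau\int_0^\tau\varphi(u)\,\dd u$$
maps $\mathscr L$ into itself, and is additive and order preserving. By Fubini's theorem,
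\begin{equation}\label{Al} A^l\varphi(\tau)=\E\,\varphi(\tau\e^{-T_l}),\end{equation}
where $T_l$ is the sum of the first $l$ terms of a sequence of independent exponential variables of mean $1$. In the first three steps below, $x$ and $y$ need not lie on $\gamma$.

\paragraph{Advancing one clock.} Let $\nu\in\mathscr P_2$ have finite entropy. At time $t=u^2$ the exponential in (\ref{EVI}) equals $\frac\tau u\exp[(H_\tau(\nu)-E_x(u))/n]$. Integrating (\ref{EVI}) over $(0,\tau^2]$ with the factor $\e^{K(\tau^2-t)}\in[1,\e^{K\tau^2}]$ gives
\begin{equation}\label{one}\begin{split}
S(W_2(\nu_{x,\tau},\nu))\le{}&\e^{K\tau^2}\big\{S(W_2(\delta_x,\nu))+2n\tau^2\big\}\\
&-4n\tau\int_0^\tau\exp\Big[\frac{H_\tau(\nu)-E_x(u)}n\Big]\dd u.\end{split}\end{equation}
Drop the last term, take $\nu=\delta_zP_t$ and let $t\to0$. This yields
\begin{equation}\label{dirac} S(W_2(\nu_{x,\tau},\delta_z))\le\e^{K\tau^2}\big\{S(\rho(x,z))+2n\tau^2\big\},\qquad z\in X.\end{equation}

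Let $\tilde\nu$ be the probability measure proportional to $\e^{-\rho(x,\cdot)^2/4\tau^2}\mu$. Relative entropy with respect to $\tilde\nu$ is non-negative, so
\begin{equation}\label{gibbs} H_\tau(\nu)\le G_x(\tau)+\frac{W_2(\delta_x,\nu)^2}{4\tau^2}-\frac n2,\end{equation}
with equality for $\nu=\tilde\nu$. Taking $\nu=\nu_{x,\tau}$ and using (\ref{dirac}) with $z=x$, we get
\begin{equation}\label{up} E_x(\tau)\le G_x(\tau)+C\tau^2.\end{equation}
In particular $E_x\in\mathscr L$. Since $\e^a\ge1+a$, (\ref{one}) shows that $AE_x(\tau)$ is finite and
\begin{equation}\label{lin}\begin{split}
S(W_2(\nu_{x,\tau},\nu))\le{}&\e^{K\tau^2}\big\{S(W_2(\delta_x,\nu))+2n\tau^2\big\}\\
&-4\tau^2\big\{n+H_\tau(\nu)-AE_x(\tau)\big\}.\end{split}\end{equation}

\paragraph{Entropy and volume ratios.} We show that for every integer $m\ge1$ and $0<\tau\le1/m$,
\begin{equation}\label{EV} E_x(\tau)\le\log v(x,\tau/m)+\frac Cm,\qquad AE_x(\tau)\ge\log v(x,m\tau)-\frac Cm.\end{equation}
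We shall use the elementary bounds
\begin{equation}\label{V} \omega_nu^n\le V(u)\le\omega_nu^n\e^{Cu},\qquad u>0.\end{equation}

Let $w=W_2(\delta_x,\tilde\nu)$. By (\ref{BG}) and (\ref{V}),
$$\int_X\rho(x,\cdot)^2\e^{-\rho(x,\cdot)^2/4\tau^2}\dd\mu\le C\tau^2\mu(B(x,\tau)).$$
The normalizing constant of $\tilde\nu$ is at least $\e^{-1/4}\mu(B(x,\tau))$, so $w\le C\tau$. Apply (\ref{lin}) to $\nu=\tilde\nu$. Its left side is non-negative and (\ref{gibbs}) is an equality, hence
\begin{equation}\label{low} G_x(\tau)-AE_x(\tau)\le\frac{\e^{K\tau^2}S(w)-w^2}{4\tau^2}+\frac n2(\e^{K\tau^2}-1)\le C\tau^2.\end{equation}

Next,
$$\e^{G_x(\tau)}=(4\pi\tau^2)^{-n/2}\int_0^\infty\mu(B(x,\tau u))\,\frac u2\e^{-u^2/4}\dd u,$$
and $q(u)=\frac12(4\pi)^{-n/2}\omega_nu^{n+1}\e^{-u^2/4}$ is a probability density on $(0,\infty)$. By (\ref{BG}) and (\ref{V}),
$$\e^{G_x(\tau)}\ge v(x,m\tau)\int_0^mq(u)\,\dd u\ge v(x,m\tau)\,\e^{-C/m}.$$
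Considering $u\ge1/m$ and $u<1/m$ separately, we also have
$$\mu(B(x,\tau u))\le v(x,\tau/m)\{V(\tau u)+V(\tau/m)\}.$$
Thus, for $\tau\le1/m$,
$$\e^{G_x(\tau)}\le v(x,\tau/m)\Big\{\int_0^\infty\e^{C\tau u}q(u)\,\dd u+\frac C{m^n}\Big\}\le v(x,\tau/m)\,\e^{C/m}.$$
These two bounds on $G_x$, together with (\ref{up}) and (\ref{low}), prove (\ref{EV}).

\paragraph{Advancing two clocks in turn.} Let $h=\rho(x,y)\in(0,1]$. First let the flow from $y$ run while $\delta_x$ is held fixed. By (\ref{dirac}),
$$S(W_2(\delta_x,\nu_{y,\tau}))\le\e^{K\tau^2}\{S(h)+2n\tau^2\}.$$
Then hold $\nu_{y,\tau}$ fixed and let the flow from $x$ run, that is, apply (\ref{lin}) to $\nu=\nu_{y,\tau}$. The terms $2n\tau^2$, $2n\tau^2$ and $-4n\tau^2$ cancel up to $C\tau^4$, and we find
$$S(W_2(\nu_{x,\tau},\nu_{y,\tau}))\le S(h)+C\tau^2(h^2+\tau^2)-4\tau^2\{E_y(\tau)-AE_x(\tau)\}.$$
By (\ref{CT}), this also holds without the last term. So the last bracket may be replaced by its positive part. Since $S(w)\ge S(h)+S'(h)(w-h)$ for all $w\ge 0$, we obtain
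\begin{equation}\label{two} W_2(\nu_{x,\tau},\nu_{y,\tau})\le h+\frac{\tau^2}{S'(h)}\Big\{C(h^2+\tau^2)-4\big(E_y(\tau)-AE_x(\tau)\big)^+\Big\}.\end{equation}
In the same way, (\ref{dirac}) gives
\begin{equation}\label{end} W_2(\delta_x,\nu_{y,\tau})\le h+\frac{C\tau^2}h.\end{equation}

\paragraph{Subdividing the geodesic.} Now let $x,y$ be as in the theorem. By (\ref{BG}) we may assume $x\ne y$. Reversing $\gamma$ if necessary, we may also assume that $x$ precedes $y$. Fix $m\ge1$, and let $x=x_0,x_1,\dots,x_m=y$ be equally spaced points of $\gamma$, with spacing $h\le\ell/m$. Set
$$D_i=(E_{x_{i+1}}-AE_{x_i})^+,\qquad 0\le i\le m-1.$$
Since $\gamma$ is minimal, the triangle inequality, (\ref{two}) and (\ref{end}) give
\begin{align*}
\ell&\le W_2(\delta_{\gamma(0)},\nu_{x,\tau})+\sum_{i=0}^{m-1}W_2(\nu_{x_i,\tau},\nu_{x_{i+1},\tau})+W_2(\nu_{y,\tau},\delta_{\gamma(\ell)})\\
&\le\ell+\frac{C\tau^2}{\delta\ell}+\frac{\tau^2}{S'(h)}\Big\{Cm(h^2+\tau^2)-4\sum_{i=0}^{m-1}D_i(\tau)\Big\}.
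\end{align*}
As $S'(h)\le C\ell/m$ and $h\le1/m$, it follows that
\begin{equation}\label{sum} \sum_{i=0}^{m-1}D_i(\tau)\le\frac C{\delta m}+Cm\tau^2,\qquad 0<\tau\le1.\end{equation}
In particular, each $D_i$ is bounded.

\paragraph{Averaging over scales.} Iterating $E_{x_{i+1}}\le AE_{x_i}+D_i$ gives
$$E_y\le A^mE_x+\sum_{i=0}^{m-1}A^{m-1-i}D_i.$$
Apply $A^j$ and average over $j=1,\dots,m$. For fixed $i$, the exponents $j+m-1-i$ are distinct and lie in $\{1,\dots,2m-1\}$. Since $D_i\ge0$,
\begin{equation}\label{avg} \frac1m\sum_{j=1}^mA^jE_y\le\frac1m\sum_{j=1}^mA^{m+j}E_x+\frac1m\sum_{l=1}^{2m-1}A^l\Big(\sum_{i=0}^{m-1}D_i\Big).\end{equation}

We evaluate this at $\tau=R/m\le1/m$. By (\ref{Al}), only scales in $(0,\tau]$ are involved. So (\ref{sum}) bounds the last term by $C/(\delta m)$. By (\ref{EV}) and (\ref{BG}), we have $AE_y\ge\log v(y,R)-C/m$ on $(0,\tau]$. Hence the left side of (\ref{avg}) is at least $\log v(y,R)-C/m$.

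For the remaining term, note that inclusion of balls and (\ref{V}) imply
\begin{equation}\label{back} v(x,a)\le v(x,b)\,(b/a)^n\e^{Cb},\qquad 0<a\le b.\end{equation}
Let $b=\e^{-4m}\tau/m$. By (\ref{EV}), (\ref{BG}) and (\ref{back}), for every $T\ge0$,
$$E_x(\tau\e^{-T})\le\log v(x,b)+n(T-4m)^++\frac Cm.$$
For $l\le2m$,
$$\E(T_l-4m)^+\le2\e^{-2m}\,\E\,\e^{T_{2m}/2}=2(2/\e)^{2m}\le\frac Cm.$$
Thus $A^lE_x(\tau)\le\log v(x,b)+C/m$ for $l\le 2m$. Since $b=R\e^{-4m}/m^2\ge R\e^{-5m}$, (\ref{avg}) and (\ref{BG}) yield
\begin{equation}\label{fin} \log v(y,R)\le\log v(x,R\e^{-5m})+\frac C{\delta m},\qquad m\ge1.\end{equation}

Let $\Lambda=\log(R/r)$. If $\Lambda\ge5$, take $m=\lfloor\Lambda/5\rfloor\ge\Lambda/10$ in (\ref{fin}) and use (\ref{BG}). If $\Lambda<5$, take $m=1$ and use $v(x,R\e^{-5})\le Cv(x,r)$, which follows from (\ref{back}). In both cases we obtain (\ref{MBG}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}] It is enough to prove local constancy, so we may assume $\ell\le1$. Let $x,y$ be interior points of $\gamma$. In (\ref{MBG}), let first $r\to0$ and then $R\to0$. This gives $\theta(y)\le\theta(x)$, and equality holds by symmetry.

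For each $r$ the function $v(\cdot,r)$ is lower semicontinuous, and hence so is $\theta=\sup_{r>0}v(\cdot,r)$. This proves the inequality at the endpoints. The convexity statements follow at once.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}] Part (1) follows from Corollary \ref{C1} and (\ref{reg}).

For (2), let $Y$ be a tangent cone at an interior point $x$ of a minimal geodesic. We use three results of \cite{CC1}: $Y$ is a metric cone, the unit ball at its vertex has volume $\omega_3\theta(x)$, and no iterated tangent cone is a half-space. The geodesic gives a line through the vertex of $Y$. By the splitting theorem \cite{CC0}, $Y$ is the product of $\R$ with a two-dimensional cone. Since half-spaces are excluded, the cross-section of this cone is a circle, and the volume identity shows that its length is $2\pi\theta(x)$. So $\theta(x)$ determines $Y$, and Corollary \ref{C1} applies.
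\end{proof}

\begin{proof}[Proof of Proposition \ref{PP}] Write points of $\R^4$ as $(s,\xi)\in\R\times\R^3$ and put $r=|\xi|$. A prime stands for $\partial_s$ and a dot for $r\partial_r$.

(a) \emph{A class of metrics.} For a continuous function $\alpha(s,r)$ on $\{r>0\}$ with values in $[0,1]$, let
$$g_\alpha=\dd s^2+\dd r^2+r^2\e^{-2\alpha}g_{S^2}.$$
This metric lies between the flat metrics $\dd s^2+\e^{-2}|\dd\xi|^2$ and $\dd s^2+|\dd\xi|^2$. So its distance extends to a complete metric $\rho_\alpha$ on $\R^4$, bi-Lipschitz to the Euclidean one. Both flat distances agree on the axis $\gamma(s)=(s,0)$, hence $\gamma$ is an isometric embedding. A point lying between two points of the axis for $\rho_\alpha$ also lies between them for the smaller flat distance, and so belongs to the axis. Thus (1) and (2) hold for every $(\R^4,\rho_\alpha)$.

We claim that if $\alpha_k\to\alpha$ locally uniformly on $\{r>0\}$, then $\rho_{\alpha_k}\to\rho_\alpha$ uniformly on bounded sets. Fix $\sigma>0$. Moving endpoints radially by at most $\sigma$, it suffices to consider curves with endpoints in $\{r\ge\sigma\}$. Replace the part of such a curve between its first and last visits to $\{r\le\sigma\}$ by a path in $\{r=\sigma\}$, consisting of a segment parallel to the axis followed by a spherical arc. For any metric in our class, this increases the length by at most $\pi\sigma$. Almost minimizing curves between points of a bounded set stay in a fixed bounded set, and $g_{\alpha_k}\to g_\alpha$ uniformly on bounded subsets of $\{r\ge\sigma\}$. Letting $k\to\infty$ and then $\sigma\to0$ proves the claim.

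(b) \emph{The choice of $\alpha$.} For $\eta\in(0,1)$, let
$$\psi_\eta(r)=(1+r^2)^{-\eta},\qquad \beta_\eta(r)=-\dot\psi_\eta(r)=2\eta r^2(1+r^2)^{-1-\eta}\le2\eta.$$
With $z=(1+r^2)^{-1}$ and $\lambda=2(1+\eta)z-2\eta$, we have
$$\dot\beta_\eta=\lambda\beta_\eta,\qquad \ddot\beta_\eta=\{\lambda^2-4(1+\eta)z(1-z)\}\beta_\eta.$$
As $\eta\to0$, uniformly in $z\in(0,1)$,
$$\frac{2\ddot\beta_\eta+\dot\beta_\eta+\beta_\eta}{\beta_\eta}\to16z^2-6z+1\ge\frac7{16},\qquad
\frac{\ddot\beta_\eta+3\dot\beta_\eta+\beta_\eta}{\beta_\eta}\to8z^2+2z+1\ge1.$$
So there is $\eta_0\in(0,1)$ such that, for $\eta\le\eta_0$, the function $\beta=\beta_\eta$ satisfies
\begin{equation}\label{cone} |\dot\beta|\le2\beta,\qquad 2\ddot\beta+\dot\beta+\beta\ge\frac\beta3,\qquad \ddot\beta+3\dot\beta+\beta\ge\frac\beta3.\end{equation}
These inequalities are preserved by rescaling $r$ and by non-negative linear combinations.

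For $j\ge1$ let $\eta_j=\eta_0/j$ and
$$\chi_j=\beta_{\eta_0}+\beta_{\eta_j}+|\psi_{\eta_j}-\psi_{\eta_0}|.$$
Then $\chi_j\le5$, and $\chi_j$ tends to $0$ at $0$ and at $\infty$. Choose $L_j>j$ with $\chi_j\le2^{-j}$ outside $[1/L_j,L_j]$. Then choose $r_j>0$ such that the intervals $I_j=[r_j/L_j,r_jL_j]$ are disjoint and $r_jL_j\to0$. By disjointness and dominated convergence,
\begin{equation}\label{sep} \sum_j\chi_j(r/r_j)\le6,\qquad \lim_{r\to0}\sum_{j:\,r\notin I_j}\chi_j(r/r_j)=0.\end{equation}

Take a smooth function $\phi:\R\to[0,1]$ with zero set $F$ and $|\phi'|,|\phi''|\le1$. With $\varepsilon=1/360$, define for $J\in\mathbb N\cup\{\infty\}$
$$p_J(r)=\varepsilon\sum_{j\le J}\beta_{\eta_j}(r/r_j),\qquad q_J(r)=\varepsilon\sum_{j\le J}\beta_{\eta_0}(r/r_j),$$
$$\alpha_J(s,r)=p_J(r)\cos^2\phi(s)+q_J(r)\sin^2\phi(s).$$
Then $\alpha_J\le p_J+q_J\le1/60$, and $\alpha_J\to\alpha_\infty$ locally uniformly on $\{r>0\}$. We set $X=(\R^4,\rho_{\alpha_\infty})$.

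(c) \emph{$X$ is a Ricci limit space.} Fix $J<\infty$, write $\alpha=\alpha_J$, and let
$$f=-\varepsilon\sum_{j\le J}\big\{\psi_{\eta_j}(r/r_j)\cos^2\phi(s)+\psi_{\eta_0}(r/r_j)\sin^2\phi(s)\big\}.$$
Then $f\le0$ and $\dot f=\alpha$, and $\alpha(s,\cdot)$ satisfies (\ref{cone}) for each $s$. The $s$-derivatives of $f$ involve only the differences $\psi_{\eta_j}-\psi_{\eta_0}$, so (\ref{sep}) gives
\begin{equation}\label{s1} |f'|,\ |f''|,\ |\alpha''|\le1.\end{equation}
By the Cauchy--Schwarz inequality, $p_J\cos\phi+q_J\sin\phi\le\sqrt{\alpha(p_J+q_J)}$. Since $|\dot p_J|\le2p_J$ and $|\dot q_J|\le2q_J$, this implies
\begin{equation}\label{s2} |\alpha'|\le\sqrt\alpha,\qquad |\dot\alpha'|\le2\sqrt\alpha.\end{equation}

For $\sigma_J>0$, put $a=r\e^{-\alpha}$ and $b=\sigma_J\e^{f/2}$, and equip $M_J=\R^4\times S^2$ with the metric
$$g_\alpha+b^2g_{S^2}=\dd s^2+\dd r^2+a^2g_{S^2}+b^2g_{S^2}.$$
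Both $\alpha$ and $f$ are smooth functions of $(s,r^2)$, and $\alpha$ vanishes at $r=0$. So this metric is smooth, and it is complete. Its Ricci tensor is block diagonal. With derivatives taken in the flat $(s,r)$-plane, the block on that plane is $-2\nabla^2a/a-2\nabla^2b/b$, and the eigenvalue on the first sphere is
$$R_1=\frac{1-|\nabla a|^2}{a^2}-\frac{\Delta a}a-\frac{2\langle\nabla a,\nabla b\rangle}{ab}.$$
The eigenvalue $R_2$ on the second sphere is obtained by exchanging $a$ and $b$. Substituting, we get
\begin{align*}
\Ric_{ss}&=2\alpha''-2\alpha'^2-f''-\tfrac12f'^2,\\
r\Ric_{sr}&=2\dot\alpha'+(1-2\dot\alpha)\alpha'-\tfrac12\alpha f',\\
r^2\Ric_{rr}&=2\ddot\alpha+\dot\alpha+\al-2\dot\alpha^2-\tfrac12\alpha^2,\\
R_1&=\frac{\ddot\alpha+3\dot\alpha+(\e^{2\alpha}-1-\alpha)-2\dot\alpha^2+\alpha\dot\alpha}{r^2}+\alpha''-2\alpha'^2+\alpha'f'.
\end{align*}
By (\ref{cone}), (\ref{s1}), (\ref{s2}) and $0\le\alpha\le1/60$,
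$$\Ric_{ss}\ge-6,\qquad |\Ric_{sr}|\le\frac{7\sqrt\alpha}r,\qquad \Ric_{rr}\ge\frac\alpha{6r^2},\qquad R_1\ge-4.$$
Hence, for $U=u\partial_s+w\partial_r$,
$$\Ric(U,U)\ge-6u^2-\frac{14\sqrt\alpha}r|uw|+\frac{\alpha w^2}{6r^2}\ge-300u^2.$$

The function $R_2-b^{-2}$ does not depend on $\sigma_J$. For fixed $J$ it is bounded, by (\ref{cone}), (\ref{s1}), (\ref{s2}) and the boundedness of $\alpha/r^2$. Since $b\le\sigma_J$, we can choose $\sigma_J\le1/J$ so that $R_2\ge0$. Then $\Ric\ge-300$ on $\{r>0\}$, and on all of $M_J$ by continuity.

The projection $M_J\to(\R^4,\rho_{\alpha_J})$ changes distances by at most $\pi\sigma_J$. By (a), $M_J$ converges to $X$ in the pointed Gromov--Hausdorff sense.

(d) \emph{The singular set.} Away from the axis $g_{\alpha_\infty}$ is a continuous Riemannian metric, so every such point is regular. Rescaling $X$ by $1/\tau$ at $\gamma(s_0)$ gives the metric of (a) associated with
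$$\alpha^\tau(s,r)=\alpha_\infty(s_0+\tau s,\tau r).$$
By (\ref{sep}) and $\beta_{\eta_j}\le2\eta_j\to0$, we have $p_\infty(r)\to0$ as $r\to0$.

If $s_0\in F$, then $\alpha^\tau\to0$ locally uniformly as $\tau\to0$, because $q_\infty$ is bounded. By (a), every tangent cone at $\gamma(s_0)$ is $\R^4$.

If $s_0\notin F$, let $c=\varepsilon\sin^2\phi(s_0)>0$. By (\ref{sep}) and $L_j\to\infty$, we have $\alpha^{r_j}\to c\beta_{\eta_0}$ locally uniformly on $\{r>0\}$. So one tangent cone at $\gamma(s_0)$ is the smooth Riemannian manifold $(\R^4,g_{c\beta_{\eta_0}})$. It is not flat, since its warping function $r\e^{-c\beta_{\eta_0}(r)}$ is not affine. Hence $\gamma(s_0)$ is singular, which proves (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below,} Duke Math. J. 163 (2014), 1405--1490.

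\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{On Harnack inequalities and optimal transportation,} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 14 (2015), 705--727.

\bibitem{BGGK} F. Bolley, I. Gentil, A. Guillin, K. Kuwada, \emph{Equivalence between dimensional contractions in Wasserstein distance and the curvature-dimension condition,} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 18 (2018), 845--880.

\bibitem{BGHZ} C. Brena, N. Gigli, S. Honda, X. Zhu, \emph{Weakly non-collapsed RCD spaces are strongly non-collapsed,} J. Reine Angew. Math. 794 (2023), 215--252.

\bibitem{CC0} J. Cheeger, T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products,} Ann. of Math. 144 (1996), 189--237.

\bibitem{CC1} J. Cheeger, T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I,} J. Differential Geom. 46 (1997), 406--480.

\bibitem{CN} T. H. Colding, A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications,} Ann. of Math. 176 (2012), 1173--1229.

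\bibitem{D} Q. Deng, \emph{H\"older continuity of tangent cones in RCD$(K,N)$ spaces and applications to nonbranching,} Geom. Topol. 29 (2025), 1037--1114.

\bibitem{DG} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below,} J. \'Ec. polytech. Math. 5 (2018), 613--650.

\bibitem{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces,} Invent. Math. 201 (2015), 993--1071.

\bibitem{ES} M. Erbar, K.-T. Sturm, \emph{Rigidity of cones with bounded Ricci curvature,} J. Eur. Math. Soc. 23 (2021), 219--235.

\bibitem{H} S. Honda, \emph{New differential operator and noncollapsed RCD spaces,} Geom. Topol. 24 (2020), 2127--2148.

\bibitem{HNW} E. Hupp, A. Naber, K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure,} Geom. Topol. 29 (2025), 443--477.

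\bibitem{K} K. Kuwada, \emph{Space-time Wasserstein controls and Bakry--Ledoux type gradient estimates,} Calc. Var. Partial Differential Equations 54 (2015), 127--161.

\bibitem{L} J. Lott, \emph{Some geometric properties of the Bakry--\'Emery--Ricci tensor,} Comment. Math. Helv. 78 (2003), 865--883.

\bibitem{N} L. Ni, \emph{The entropy formula for linear heat equation,} J. Geom. Anal. 14 (2004), 87--100; Addenda, 369--374.

\bibitem{P} A. Petrunin, \emph{Parallel transportation for Alexandrov space with curvature bounded below,} Geom. Funct. Anal. 8 (1998), 123--148.

\bibitem{St} K.-T. Sturm, \emph{On the geometry of metric measure spaces. II,} Acta Math. 196 (2006), 133--177.

\bibitem{W} F.-Y. Wang, \emph{Equivalent semigroup properties for the curvature-dimension condition,} Bull. Sci. Math. 135 (2011), 803--815.

\end{thebibliography}
\end{document}
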